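\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{{\mathbb C}} \def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}}
\def\HH{{\cal H}} \def\DD{{\cal D}} \def\FF{{\cal F}} \def\JJ{{\cal J}}
\def\GG{{\cal G}} \def\id{{\rm id}} \def\Ad{{\rm Ad}\,} \def\Tr{{\rm Tr}\,}
\def\Diff{\widetilde{\rm Diff}} \def\Vir{{\rm Vir}} \def\supp{{\rm supp}\,}
\def\QED{\hspace*{\fill}$\square$}
\newcounter{nummer}[section]
\renewcommand{\thenummer}{\arabic{section}.\arabic{nummer}}
\newenvironment{satz}[1]{\refstepcounter{nummer}\vskip5pt
       \noindent\bf #1 \thenummer. \it}{\rm\vskip3pt}
\newenvironment{beweis}[1]{\vskip3pt\noindent\it Proof#1.\rm}{\QED\vskip3pt}
\begin{document}
\title{Virasoro Symmetry and Modular Invariance\\ from Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every M\"obius covariant net in two dimensions which is
Haag dual, split and of finite $\mu$-index is diffeomorphism covariant.
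It thus possesses chiral stress-energy tensors. If its partition function
is finite, then this function is invariant under $\tau\mapsto-1/\tau$ if
and only if the net has no superselection sectors. Neither the existence
nor the rationality of chiral observables is assumed.
\end{abstract}

\section{Introduction and results}

Almost every treatment of two-dimensional conformal quantum field theory
starts from two hypotheses: there is a stress-energy tensor, and the
partition function is modular invariant. Neither is among the principles
of local quantum physics. Both stand behind the description of a
two-dimensional theory $B$ by a canonical tensor product subfactor
$A_L\otimes A_R\subset B$ \cite{R1,R2}. That description needs a supply
of chiral observables, and in \cite{R1} it is postulated that they
generate the M\"obius transformations. Modular invariance of the coupling
matrix needs a further reason, and Rehren suggested \cite{R3} that this
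should be the absence of superselection sectors of $B$.

In this article both hypotheses are derived from duality properties of
the local algebras. We construct the stress-energy tensor
(Thm.\ \ref{A}), and we prove Rehren's criterion for the partition
function itself, whether the theory is rational or not (Thm.\ \ref{B}).

We use light-ray coordinates $u=\vartheta+t$, $v=\vartheta-t$ on the
covering of the Einstein cylinder. Let $\Diff$ be the group of increasing
diffeomorphisms of $\RR$ which commute with the shift by $2\pi$. Let
$M\subset\Diff$ be the covering group of the M\"obius group, generated by
the {\em M\"obius fields}, i.e., the linear combinations of $1,\cos,\sin$.
Put $G=M\times M$. A {\em double cone} is a set
$O=I\times J=(a,b)\times(c,d)$ with $|I|,|J|<2\pi$. Its left and right
corners are $(a,c)$ and $(b,d)$, and its causal complement is
$O'=(b,a+2\pi)\times(d,c+2\pi)$. A point $(x,y)\in O$ {\em divides} $O$
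into $O_-=(a,x)\times(c,y)$ and $O_+=(x,b)\times(y,d)$. A {\em chain} is a
family of double cones $O_1,\dots,O_n$ such that the right corner of each
$O_k$ is the left corner of $O_{k+1}$, where $O_{n+1}=O_1+(2\pi,2\pi)$.

\begin{satz}{Definition}
A {\em M\"obius covariant net} is an isotonous family of von Neumann
algebras $B(O)$ on a separable Hilbert space $\HH$ with
$B(O')\subset B(O)'$, together with a continuous unitary representation
$U$ of $G$ such that $\alpha_g=\Ad U(g)$ maps $B(O)$ onto $B(gO)$. The
shift by $(s,s')$ is represented by $e^{isL_0-is'\bar L_0}$, where
$L_0,\bar L_0\geq0$ and $e^{2\pi i(L_0-\bar L_0)}=1$. Up to a phase there
is a unique invariant unit vector $\Omega$, and it is cyclic. Its state
is denoted by $\omega$.
\end{satz}

\begin{satz}{Definition} {\rm \cite{KLM,KL1}}
The net is {\em completely rational} if the following hold.

(R1) $B(O)=B(O_-)\vee B(O_+)$ for every division of a double cone.

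(R2) For every chain $O_1,\dots,O_4$, the algebra $B(O_1)\vee B(O_3)$ is
naturally isomorphic to $B(O_1)\otimes B(O_3)$.

(R3) For every such chain, the index $\mu$ of the inclusion
$$B(O_1)\vee B(O_3)\subset(B(O_2)\vee B(O_4))'$$
is finite.
\end{satz}

Condition (R1) is Haag duality on Minkowski space, and (R2) is the split
property. The number $\mu$ does not depend on the chain, and $\mu=1$ if
and only if $B$ has no non-trivial sectors \cite{KLM,KL1}. The word
``rational'' refers here to the sectors of $B$ itself. It does not ask
$B$ to be a finite extension of chiral observables, or to have any. We
can now state our first result.

\begin{satz}{Theorem}\label{A}
Let $B$ be a completely rational M\"obius covariant net. Then $U$ extends
to a continuous projective unitary representation $V$ of
$\Diff\times\Diff$ such that
$$V(\gamma)B(O)V(\gamma)^*=B(\gamma O),\qquad
V(\gamma)\in B(O)'\quad\hbox{if}\quad\gamma\vert_O=\id .$$
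In particular, the chiral observables $A_L(I)=\bigcap_JB(I\times J)$ and
$A_R(J)=\bigcap_IB(I\times J)$ contain Virasoro nets $\Vir_{c_L}$ and
$\Vir_{c_R}$ which generate $U$.
\end{satz}

A central charge may vanish. This happens for a net $A$ on the circle,
which we regard as the two-dimensional net $B(I\times J)=A(I)$.

\begin{satz}{Corollary}
Every completely rational M\"obius covariant net on $S^1$ in the sense of
{\rm\cite{KLM}} is diffeomorphism covariant.
\end{satz}

With the central charges available, one can form the partition function
$$Z(\tau)=\Tr q^{L_0-c_L/24}\,\bar q^{\,\bar L_0-c_R/24},
\qquad q=e^{2\pi i\tau}.$$

\begin{satz}{Theorem}\label{B}
Let $B$ be a completely rational M\"obius covariant net such that
$e^{-\beta(L_0+\bar L_0)}$ is of trace class for one $\beta>0$. Then $Z$
converges on the whole upper half-plane, and
$$\lim_{t\to\infty}\;\frac{Z(it)}{Z(i/t)}=\sqrt\mu .$$
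The following conditions are equivalent.

(M1) $\mu=1$, i.e., $B$ has no non-trivial superselection sectors.

(M2) $Z(-1/\tau)=Z(\tau)$ for all $\tau$.\\[2pt]
If they hold, then $c_L-c_R\in8\ZZ$, and $Z$ is invariant under
$SL(2,\ZZ)$ up to powers of the cube root of unity
$e^{2\pi i(c_L-c_R)/24}$.
\end{satz}

Theorem \ref{A} is a quantum Noether theorem. The split property has long
been known to give local implementers of symmetries \cite{BDL1}. These
are far from unique, and densities have been recovered from them in
particular models \cite{Ca}. The existence problem for diffeomorphism
symmetry on the circle is discussed in \cite{CW,W}. Some assumption is
needed: generalized free fields violate (R1), infinite tensor products
\cite{CW} violate (R2), and these have no stress-energy tensor. In the
opposite direction, diffeomorphism covariance on the circle implies the
split property \cite{MTW} and the trace class condition \cite{HT}. For
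chiral nets the last hypothesis of Thm.\ \ref{B} is therefore redundant.

When $B$ is a finite extension of completely rational chiral nets,
M\"uger showed that $\mu=1$ if and only if the coupling matrix
intertwines the statistics matrices $S$ and $T$; see
\cite[Thm.\ 3.1]{KL1}. This is a statement about tensor categories. It
bears on $Z$ only when the chiral characters are known to transform with
those matrices. The general equivalence of (M1) and (M2), and the relation
between $\mu$ and the failure of (M2), were put forward on the basis of
the replica trick by Benedetti, Casini, Kawahigashi, Longo and Mag\'an
\cite{BCKLM}. Theorem \ref{B} proves them for all nets of finite
$\mu$-index. It thereby supplies the input of the modular bootstrap,
used for instance in the recent classification of theories with $c=1$
\cite{EL}.

The proofs build on several earlier ideas. Product states on two
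intervals are known to have geometric modular groups \cite{SW,KL2}.
Piecewise M\"obius maps were brought into the subject in \cite{CW,W}. The
passage to a double covering follows \cite{LX}, where diffeomorphism
covariance is assumed. Positivity of the energy was obtained from modular
theory in \cite{BCL}. The new steps are the separation of the two
chiralities (Lemma \ref{kink}), the construction of local generators with
energy bounds and of a density from them (Lemmas \ref{Q} and \ref{T}),
and the interpretation of $Z$ as the fourth power of an $L^4$ norm which
is shared by an algebra and its commutant (Sect.\ 4).

\section{Piecewise M\"obius transformations}

From now on $B$ is completely rational. We use the following standard
facts \cite{BGL,KL1}. Each $B(O)$ is a factor with cyclic and separating
vector $\Omega$, and $B(O)'=B(O')$. The net is continuous from the inside
and from the outside. The modular group of $(B(I\times J),\omega)$ is
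given by
$$\Lambda_{I\times J}(t)=(\Lambda_I(t),\Lambda_J(-t))\in G,\qquad
\Lambda_I(t)=\exp(-2\pi t\,b_I),$$
where $b_I$ is the M\"obius field which is positive on $I$ and vanishes
at its endpoints with slopes $\pm1$. By (R1) the algebras of any chain
act irreducibly together. Hence a unitary is fixed up to a phase by its
adjoint action on them.

For a chain $O_1,\dots,O_4$ put
$$N=B(O_1)\vee B(O_3),\qquad N^\circ=B(O_2)\vee B(O_4),\qquad
\hat N=(N^\circ)'.$$
The subfactor $N\subset\hat N$ is irreducible and of finite index, so it
has a unique normal conditional expectation $E$. Given faithful normal
states $\varphi_k$ on $B(O_k)$, we form the states
$\psi=\varphi_1\otimes\varphi_3$ on $N$ and
$\psi^\circ=\varphi_2\otimes\varphi_4$ on $N^\circ$, and Connes' spatial
derivative \cite{Co}
\begin{equation}\label{Delta}
\Delta=\frac{d(\psi\circ E)}{d\psi^\circ}.
\end{equation}

\begin{satz}{Lemma}\label{spatial}
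1. On $B(O_k)$, $\Ad\Delta^{it}$ equals $\sigma^{\varphi_k}_t$ for odd
$k$, and $\sigma^{\varphi_k}_{-t}$ for even $k$.

2. Let a second chain $\check O_k$ arise by moving some corners of $O_1$
and $O_3$ into the interior of these double cones. Then $\check E$ is the
restriction of $E$. If for each $k$ the states $\check\varphi_k$ and
$\varphi_k$ agree on the smaller of their two algebras, then
$\Delta\leq\check\Delta$.
\end{satz}
\begin{beweis}{}
The first assertion holds because the modular group of $\psi\circ E$
restricts to that of $\psi$.

Let $x\in(\check N^\circ)'$. For $k=1,3$, the algebras of the components
of the causal complement of $\check O_k$ in $O_k$ lie in $N$ and commute
with $x$. They therefore commute with $E(x)$. By (R1) and duality, their
relative commutant in $B(O_k)$ is $B(\check O_k)$. So $E(x)\in\check N$
by (R2), and $E$ restricts to $\check E$ by uniqueness.

The $\check\psi^\circ$-bounded vectors $\xi$ form a core for
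$\check\Delta^{1/2}$. On them
$\|\check\Delta^{1/2}\xi\|^2=\psi\circ E(\check R_\xi\check R_\xi^*)$,
where $\check R_\xi$ is the map $y\mapsto y\xi$ on the GNS space of
$\check\psi^\circ$. The corresponding map $R_\xi$ for $\psi^\circ$ is the
restriction of $\check R_\xi$ to a subspace. Hence
$R_\xi R_\xi^*\leq\check R_\xi\check R_\xi^*$, which gives
$\Delta\leq\check\Delta$.
\end{beweis}

Let $n(s)$, $s\in\RR$, be the elements of $M$ which fix $0$ with
derivative $1$. In the coordinate $x=\tan\frac u2$ they act by
$x\mapsto x/(1+sx)$. Let $k_s$ be the map which is the identity for
$u\leq0$ and equals $n(s)$ for $u\geq0$. Lemma \ref{spatial} produces
such breaks at a single point, in both coordinates at once. The next
lemma produces a break in one coordinate along a whole light ray.

\begin{satz}{Lemma}\label{kink}
Let $s>0$, and let $I\times J$ be a double cone with $I=(a,b)\ni0$. There
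is a unitary $W$ such that $\Ad W$ is the identity on $B((a,0)\times J)$
and equals $\alpha_{(n(s),1)}$ on $B((0,b)\times J)$. It maps
$B(I\times J)$ onto $B(k_sI\times J)$.
\end{satz}
\begin{beweis}{}
Call $(s,s')\in\RR^2$ admissible if there are a unitary $W$ and a double
cone $O$, divided by the origin, such that $\Ad W$ is the identity on
$B(O_-)$ and equals $\alpha_{(n(s),n(s'))}$ on $B(O_+)$. Since $O$ may be
shrunk, the admissible pairs form a subgroup of $\RR^2$. Conjugation by
dilations shows that it is invariant under independent positive
rescalings of $s$ and $s'$.

Take a chain $O_1,\dots,O_4$ in which $O_1$ and $O_2$ meet at the origin,
let $\varphi_k=\omega$, and fix $t\neq0$. The unitary
$U(\Lambda_{O_1}(-t))\Delta^{it}$ acts trivially on $B(O_1)$, and by
$\Lambda_{O_1}(-t)\Lambda_{O_2}(-t)$ on $B(O_2)$. Each component of this
element fixes $0$ with derivative $1$. Each is non-trivial, because its
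two factors have different second fixed points. So some pair with
$ss'\neq0$ is admissible, and therefore all pairs are.

Now let $W$ and $O=I_0\times J_0$ belong to the pair $(1,0)$, and write
$n=(n(1),1)$. Consider the weakly closed space ${\cal W}$ of bounded
operators $Y$ with
\begin{equation}\label{intertw}
Yx=xY\quad(x\in B(O_-)),\qquad Yx=\alpha_n(x)Y\quad(x\in B(O_+)).
\end{equation}
By (R1), ${\cal W}=WB(O')$. Hence $\omega$ does not vanish on ${\cal W}$.
Also ${\cal W}\subset B(O_-')$. Let $\delta_r\in1\times M$ be dilations
about $v=0$, expanding for $r>0$, with no other fixed point in
$\bar J_0$. For $r\geq0$ we have $\delta_rO_\pm\supset O_\pm$, and
$\delta_r$ commutes with $n$. So $\alpha_{\delta_r}$ maps ${\cal W}$ into
itself. A weak limit point of averages over $0\leq r\leq r_0$, as
$r_0\to\infty$, yields a $\delta$-invariant $Y\in{\cal W}$ with
$\omega(Y)\neq0$.

By Mautner's lemma, a vector fixed by the dilations is fixed by $M$. So
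$Y\Omega$ is invariant under $1\times M$. For $g\in1\times M$ close to
the identity, $Y$ and $\alpha_g(Y)$ lie in a common local algebra and
agree on $\Omega$. Hence $Y$ commutes with $U(1\times M)$. The relations
(\ref{intertw}) therefore hold on the algebras of the two half-strips
$O\cap\{u<0\}$ and $O\cap\{u>0\}$.

On the other hand $Yx=WxW^*Y$ for all $x\in B(O)$, and
$WB(O)W^*=B(k_1I_0\times J_0)$ by (R1). For $x$ in the first or second
half-strip algebra, put $z=WxW^*-x$ or $z=WxW^*-\alpha_n(x)$,
respectively. Then $z$ lies in the factor $WB(O)W^*$, the operator
$YW^*\neq0$ lies in its commutant, and $zYW^*=0$. Thus $z=0$. This proves
the lemma for $I_0\times J_0$ and $s=1$.

Conjugating $W$ with $U(1\times M)$, we may replace $J_0$ by any $J$.
Next conjugate with a dilation by a factor $\lambda$ about $u=0$ which
has no other fixed point in $\bar I$. For all large $\lambda$ this gives
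the claim for $I\times J$ with parameter $1/\lambda$. Choose $\lambda$
such that $\lambda s$ is an integer. Since $k_{1/\lambda}I\subset I$, the
power $W^{\lambda s}$ has the required properties.
\end{beweis}

We call a map between intervals {\em piecewise M\"obius} if it is $C^1$
and every bounded subinterval splits into finitely many pieces on which
it agrees with elements of $M$.

\begin{satz}{Proposition}\label{PM}
Let $\gamma=(\gamma_L,\gamma_R)$ be a pair of piecewise M\"obius maps
taking a double cone $O$ onto a double cone. There is a unique
isomorphism $\alpha_\gamma:B(O)\to B(\gamma O)$ which equals $\alpha_g$
on $B(O_1)$ whenever $O_1\subset O$ and $\gamma\vert_{O_1}=g\in G$. These
isomorphisms are compatible with restriction and composition.
\end{satz}
\begin{beweis}{}
By (R1), every local algebra is generated by the algebras of smaller
double cones which avoid any given finite set of light rays. This gives
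uniqueness. It also shows that restrictions, products and inverses of
such isomorphisms are again of the stated kind.

For existence we may thus treat one coordinate at a time, say $u$, and
use induction on the number of breaks. At a break, $\gamma_L''$ jumps.
Passing to the inverse if necessary, we may assume that the jump is
negative, and we may place it at $0$. Then
$\gamma_L=\gamma_1\circ k_s$ for a suitable $s>0$, where $\gamma_1$ is
defined on $k_sI$ and has one break less. Lemma \ref{kink} completes the
induction.
\end{beweis}

\begin{satz}{Lemma}\label{slice}
Let $\gamma$ be a pair of piecewise M\"obius maps of $\RR$ commuting with
the shift by $2\pi$. A unitary which implements $\alpha_\gamma$ on the
algebras of one chain implements it on every $B(O)$.
\end{satz}
\begin{beweis}{}
Call $O$ good if the unitary implements $\alpha_\gamma$ on $B(O)$. This
property passes to smaller double cones, and by (R1) from the two parts
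of a division to the whole. Let $\Gamma$ be the periodic polygon through
the left and right corners of the chain. Every double cone with both
these corners on $\Gamma$ is good. Hence all points within some distance
$\varepsilon$ of $\Gamma$ have good neighbourhoods, where $\varepsilon$
depends only on the shape of $\Gamma$. By subdivision, the double cones
with corners on $\Gamma+(s,0)$ are good for $|s|<\varepsilon$, and by
iteration for all $s$. So every point has a good neighbourhood.
Subdividing an arbitrary $O$ along its diagonal finishes the proof.
\end{beweis}

\section{Construction of the stress-energy tensor}

We first put the theory on a cylinder of twice the circumference. Take an
element of $M$ which maps $[0,\pi]$ onto $[0,\frac\pi2]$, and extend it
from this interval to an odd function $\nu$ with
$\nu(u+2\pi)=\nu(u)+\pi$. Its symmetry about $0$ and $\pi$ makes $\nu$ a
$C^1$ map, so it is piecewise M\"obius. Put
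$$\tilde B(I\times J)=B(\nu I\times\nu J)\qquad(|I|,|J|<4\pi).$$
This net satisfies (R1) and duality, with period $4\pi$ in place of
$2\pi$. For a double cone $O$, Prop.\ \ref{PM} gives an isomorphism
$\pi_O=\alpha_{(\nu,\nu)}:B(O)\to\tilde B(O)$. For a pair $\gamma$ of
piecewise M\"obius maps commuting with the shift by $4\pi$, it gives
isomorphisms
$$\tilde\alpha_\gamma=\alpha_{\nu\gamma\nu^{-1}}:\;
\tilde B(I\times J)\to\tilde B(\gamma(I\times J)),$$
which depend only on the restriction of $\gamma$ to $I\times J$. For
$g\in G$ we have $\tilde\alpha_g\pi_O=\pi_{gO}\alpha_g$.

\begin{satz}{Proposition}
The action $\tilde\alpha$ of $G$ is implemented by a continuous unitary
representation $\tilde U$ with positive energy.
\end{satz}
\begin{beweis}{}
For a double cone $O$, the images under $\nu$ of $O,O',O'',O'''$ form a
chain; here $O''=O+(2\pi,2\pi)$. Equip its four algebras with the states
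$\omega\circ\pi^{-1}$, and let $\Delta_O$ be the operator (\ref{Delta}).
Since $\Lambda_{O'}(t)=\Lambda_O(-t)$, Lemmas \ref{spatial} and
\ref{slice} show that $\Delta_O^{it}$ implements
$\tilde\alpha_{\Lambda_O(t)}$. The generators of the groups $\Lambda_O$
span the Lie algebra of $G$. Products of six such groups therefore give
implementers which depend continuously on $g$ near the identity. We
obtain a continuous projective representation, and by Bargmann's theorem
it lifts to a unitary representation $\tilde U$.

Write $\tilde U(\Lambda_O(t))=e^{itK_O}$. The construction of $\Delta_O$
is natural, so $\tilde U(g)\Delta_O\tilde U(g)^*=\Delta_{gO}$. Hence
$\log\Delta_O-K_O$ is a constant independent of $O$. Let
$\check O=\check I\times\check J$ arise from $O=I\times J$ by moving the
left corner inwards. By Lemma \ref{spatial} and the operator monotonicity
of the logarithm, $K_{\check O}-K_O\geq0$ on smooth vectors. This
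operator is the generator for the pair of fields
$2\pi(b_I-b_{\check I},\,b_{\check J}-b_J)$. Let $\check J$ tend to $J$.
Since $b_I-b_{\check I}$ is a positive multiple of $1-\cos(u-b)$, where
$b$ is the right endpoint of $I$, this last field has a positive
generator. Averaging over $b$ shows that the shifts of $u$ have a
positive generator. The other coordinate is treated in the same way.
\end{beweis}

We concentrate on the coordinate $u$. For a M\"obius field $p$ write
$\tilde U(\exp tp,1)=e^{itP(p)}$, and put $L=P(1)$. Positivity of the
energy implies $\|P(p)\xi\|\leq C_p\|(L+1)\xi\|$. Thus the Fr\'echet space
$\DD=\bigcap_n{\rm Dom}(L^n)$ is the space of smooth vectors for
$M\times1$. In this section, test functions are smooth and
$4\pi$-periodic, and we write $\{f,h\}=f'h-fh'$.

Let $p_\theta(u)=1-\cos(u-\theta)$. Let $f_\theta$ be the $4\pi$-periodic
field which equals $p_\theta$ on $[\theta,\theta+2\pi]$ and vanishes on
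$[\theta+2\pi,\theta+4\pi]$. Its flow is piecewise M\"obius. The purpose
of the double covering is that $p_\theta=f_\theta+f_{\theta+2\pi}$ is now
a sum of two commuting positive fields.

\begin{satz}{Lemma}\label{Q}
There is a unique self-adjoint operator $Q_\theta$ with
$\inf{\rm spec}\,Q_\theta=0$ such that $e^{itQ_\theta}$ implements
$\tilde\alpha_{(\exp tf_\theta,\id)}$. It satisfies
$$\|Q_\theta\xi\|\leq\|P(p_\theta)\xi\|\qquad(\xi\in{\rm Dom}(L)).$$
For $g=(g_L,g_R)\in G$ one has
$\tilde U(g)Q_\theta\tilde U(g)^*=\lambda Q_{g_L\theta}$, where
$\lambda>0$ is defined by $(g_L)_*f_\theta=\lambda f_{g_L\theta}$.
\end{satz}
\begin{beweis}{}
The group $e^{itP(p_\theta)}$ has a positive generator and normalizes the
factor $R=\tilde B((\theta,\theta+2\pi)\times(0,2\pi))$. By the
Borchers--Arveson theorem \cite[Thm.\ 3.2.46]{BR}, its action on $R$ is
implemented by a unitary group $e^{itQ_\theta}$ in $R$ with positive
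generator. We normalize this generator as stated. The group acts
trivially on $R'=\tilde B((\theta+2\pi,\theta+4\pi)\times(2\pi,4\pi))$.
By Lemma \ref{slice} it implements the flow of $f_\theta$ everywhere.

Now $e^{itP(p_\theta)}=e^{itQ_\theta}e^{itQ'}$ with $Q'$ affiliated with
$R'$. Non-zero spectral projections of $Q_\theta$ and of $Q'$ have a
non-zero product, because $R$ is a factor. Hence $P(p_\theta)\geq0$
forces $Q'\geq0$, and the estimate follows. Implementers are unique up to
a phase, so the normalization gives uniqueness and covariance.
\end{beweis}

In particular $Q_\theta=e^{i\theta L}Q_0e^{-i\theta L}=Q_{\theta+4\pi}$.
For a test function $h$, the integral
$Q(h)=\int_0^{4\pi}h(\theta)Q_\theta\,d\theta$ therefore maps $\DD$ into
$\DD$, and $Q(h)\xi$ is jointly continuous in $h$ and $\xi$. The
associated field $F=\int_0^{4\pi}h(\theta)f_\theta\,d\theta$ is
$$F(u)=\int_{u-2\pi}^uh(\theta)(1-\cos(u-\theta))\,d\theta,
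\quad\hbox{so that}\quad F'''+F'=h-h(\,\cdot-2\pi).$$
Call $F$ {\em antiperiodic} if $F(u+2\pi)=-F(u)$. On antiperiodic test
functions $\partial^3+\partial$ is bijective. So each antiperiodic $F$
comes from exactly one antiperiodic $h$, and we define
$$D(F)=\tfrac12\,Q(F'''+F').$$
Lemma \ref{Q} gives $\tilde U(g)D(F)\tilde U(g)^*=D((g_L)_*F)$, and hence
\begin{equation}\label{covD}
i[P(p),D(F)]=D(\{p,F\}).
\end{equation}

One should think of $D$ as the difference of the energy densities on the
two sheets. To separate them we need a notion of support. In the rest of
this section, an {\em operator} is a linear map $\DD\to\DD$ which has a
formal adjoint $\DD\to\DD$. For an open interval $I$ with $|I|<4\pi$, let
$\FF(I)$ be the closed linear span of all $\tilde B(I_1\times J)$ with
$\bar I_1\subset I$ and $J$ arbitrary. The closure is taken among the
sesquilinear forms on $\DD$, in the topology of pointwise convergence.
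The commutator of an operator with a form is a form, and depends
continuously on the latter. An operator {\em vanishes at} $u$ if it
commutes with $\FF(I)$ for some $I\ni u$. Its {\em support} is the closed
subset of $\RR/4\pi\ZZ$ where it does not vanish.

\begin{satz}{Lemma}\label{loc}
1. Commutators with $P(p)$ or $D(F)$ map $\FF(I)$ into itself.

2. If $F$ equals a M\"obius field $p$ on $I$, then $D(F)-P(p)$ commutes
with $\FF(I)$.

3. An operator which vanishes at all points of $I$ commutes with
$\FF(I)$. An operator with support in $I$ belongs to $\FF(I)$. An
operator with empty support is a scalar.
\end{satz}
\begin{beweis}{}
Let $x\in\tilde B(I_1\times J)$ with $\bar I_1\subset I$. The form
$i[Q_\theta,x]$ is the derivative at $t=0$ of
$e^{itQ_\theta}xe^{-itQ_\theta}$, which lies in $\FF(I)$ for small $t$.
The same applies to $P(p)$. Integration over $\theta$ gives 1.

In 2, the function $h=\frac12(F'''+F')$ vanishes on $I+2\pi\ZZ$. For
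$\theta$ outside this set, $f_\theta$ coincides on $I$ with a M\"obius
field $q_\theta$, namely $p_\theta$ or $0$. Then
$[Q_\theta,x]=[P(q_\theta),x]$. The M\"obius field
$\int h(\theta)q_\theta\,d\theta$ equals $F$ on $I$, so it is $p$. This
proves 2.

Let $X$ be an operator. The bounded $x$ such that $x$ and $x^*$ commute
with the closure $\bar X$ form a von Neumann algebra. If $X$ commutes
with $\FF(I)$, this algebra contains
$\int\chi(s)e^{isL}xe^{-isL}ds$ for $x$ as above and smooth $\chi$ of
small support, since these elements preserve $\DD$. So it contains $x$.
By (R1) it then contains $\tilde B(I_1\times J)$ whenever $\bar I_1$
avoids the support of $X$. This gives the first claim of 3, and by
irreducibility the third. If the support lies in $I$, duality shows that
$\bar X$ is affiliated with some $\tilde B(I_1\times J)$,
$\bar I_1\subset I$. Its bounded truncations converge to $X$ on $\DD$.
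\end{beweis}

We write $X\equiv Y$ if $X-Y$ is a scalar.

\begin{satz}{Lemma}\label{T}
There are operators $T(f)$, linear in the test function $f$, such that
$T(f)\xi$ is jointly continuous, $T(f)$ has support in $\supp f$, and
$T(\bar f)$ is its formal adjoint. For antiperiodic $F$ and M\"obius
fields $p$,
$$T(F)=D(F),\qquad T(p)=P(p),\qquad i[P(p),T(f)]\equiv T(\{p,f\}),$$
and the last relation is an equality for $p=1$.
\end{satz}
\begin{beweis}{}
Put $f^-=f-f(\,\cdot+2\pi)$. Suppose first that $f$ is supported, modulo
$4\pi$, in an open interval $I$ with $|I|<2\pi$. We claim that
\begin{equation}\label{split}
D(f^-)=X_f+X_f',
\end{equation}
where $X_f$ has support in $\supp f$ and $X'_f$ has support in
$\supp f+2\pi$. By Lemma \ref{loc}(3), such a decomposition is unique up
to a scalar.

Given a M\"obius field $p$, fix an antiperiodic $F$ which equals $p$ on
$I$. For $h$ supported in $I$, (\ref{covD}) gives
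$$D(\{p,h\}^-)=\tfrac i2[P(p)+D(F),D(h^-)]+\tfrac i2[P(p)-D(F),D(h^-)].$$
By Lemma \ref{loc}(1) and the Jacobi identity, each of these commutators
vanishes wherever one of its two entries does. By Lemma \ref{loc}(2),
$D(h^-)$ vanishes outside $\supp h^-$, $P(p)+D(F)$ vanishes on $I+2\pi$,
and $P(p)-D(F)$ vanishes on $I$. So the two terms have support in
$\supp h$ and in $\supp h+2\pi$. The claim now follows from the Casimir
identity
$$2f=\{\cos,\{\cos,f\}\}+\{\sin,\{\sin,f\}\}-\{1,\{1,f\}\}.$$

Using these explicit formulae and a fixed partition of unity, we obtain a
linear and continuous map $f\mapsto X_f$ on all test functions, with
$X_f$ supported in $\supp f$. Uniqueness in (\ref{split}) has three
consequences. First, $X_{\bar f}$ is adjoint to $X_f$ up to a scalar.
Second, $X'_f\equiv-X_{f(\cdot+2\pi)}$, so that $X_F\equiv D(F)$ for
antiperiodic $F$. Third, $i[P(p),X_f]\equiv X_{\{p,f\}}$, by (\ref{covD})
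and because commutators with $P(p)$ do not enlarge supports.

Given $u$, choose $f$ of small support with $f=p$ near $u$. Then
$X_p-X_f$, $X_f-D(f^-)$ and $D(f^-)-P(p)$ all vanish at $u$. Hence
$X_p\equiv P(p)$.

Finally we fix the scalars by putting $T(1)=L$ and $T(f')=-i[L,X_f]$.
Then $T(f)\equiv X_f$, and the asserted equalities follow because
scalars drop out of commutators.
\end{beweis}

The next step is a variant of the L\"uscher--Mack argument \cite{Ma}. We
have no invariant vector for $\tilde U$ at our disposal, and use Lemma
\ref{Q} instead to bound the order of the commutator.

\begin{satz}{Proposition}\label{Vir}
Let $T_m=T(e^{imu})$, $m\in\frac12\ZZ$. There is a real number $c$ such
that
$$[T_m,T_n]=(m-n)T_{m+n}+\tfrac c6(m^3-m)\delta_{m+n,0}.$$
\end{satz}
\begin{beweis}{}
Let $\xi,\eta$ have bounded spectral support for $L$. Such vectors are
dense in $\DD$. By Lemma \ref{loc}(3), $T(f)$ and $T(h)$ commute if $f$
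and $h$ are supported in disjoint intervals. So the distribution
$\langle\eta,[T(u),T(u')]\xi\rangle$ is supported on the diagonal.
Consequently, for fixed $k$, the matrix element
$\langle\eta,[T_m,T_{k-m}]\xi\rangle$ is a polynomial in $m$.

The polynomial $w(m)=\langle\xi,[T_m,T_{-m}]\xi\rangle$ is odd. Since
$T_m$ lowers $L$ by $m$, we have $T_m\xi=0$ and $w(m)=\|T_{-m}\xi\|^2$
for large $m$. For $m\in\ZZ+\frac12$,
$$T_m=\tfrac i2(m-m^3)\,Q(e^{im\theta}).$$
The function $\theta\mapsto Q_\theta\xi$ is continuous. By Bessel's
inequality, the sum of $w(m)m^{-6}$ over large $m\in\ZZ+\frac12$
converges. Thus $w$ has degree at most $4$, and being odd, at most $3$.
It follows that $\|T_m\xi\|=O(|m|^{3/2})$, so all the above polynomials
have degree at most $3$.

By Lemma \ref{T}, $[T_m,T_{k-m}]-(2m-k)T_k$ is a scalar if $m$ or $k-m$
lies in $\{0,\pm1\}$. For $k\neq0$ this scalar is zero, because the
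operator lowers $L$ by $k$. This gives at least four zeros in $m$, so the
expression vanishes identically. For $k=0$ it vanishes at $m=0,\pm1$, and
so equals $(m^3-m)C$ with an operator $C$. By continuity,
$$i[T(f),T(h)]-T(\{f,h\})=-\frac C{4\pi}\int_0^{4\pi}(f'''+f')h .$$
In any interval we can choose $f$ and $h$ for which the integral is not
zero. So $C$ has support in every interval, and is a scalar.
\end{beweis}

\begin{beweis}{ of Theorem \ref{A}}
By Prop.\ \ref{Vir}, the operators $\ell_n=2T_{n/2}-\frac c8\delta_{n,0}$,
$n\in\ZZ$, form a unitary representation of the Virasoro algebra with
central charge $c$, and $\ell_0$ is bounded below. Diagonalizing
$e^{2\pi i\ell_0}$, which commutes with all $\ell_n$, exhibits it as a
direct integral of unitary lowest weight modules. It therefore integrates
\cite{GW,TL}: for real $f$ the operator $T(f)$ is essentially
self-adjoint, and there is a continuous projective representation
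$\tilde V$ of the diffeomorphisms of $\RR$ commuting with the shift by
$4\pi$ such that $\tilde V(\exp f)=e^{iT(f)}$.

By construction $\tilde V$ extends $\tilde U\vert_{M\times1}$ and
commutes with $\tilde U(1\times M)$. The compactly supported
diffeomorphisms of an interval form a simple group, and so are generated
by flows. The proof of Lemma \ref{loc}(3) and inner continuity thus show
that $\tilde V(\gamma)$ commutes with all $\tilde B(I\times J)$ if
$\gamma\vert_I=\id$.

We return to the original cylinder. Let $\gamma$ have compact support in
an interval $I$ with $|I|<2\pi$. Let $\gamma^{(1)}$ and $\gamma^{(2)}$ be
its extensions with periods $2\pi$ and $4\pi$. By duality
$\tilde V(\gamma^{(2)})\in\tilde B(I\times J)$ for every $J$, and we put
$$V_L(\gamma^{(1)})=\pi_{I\times J}^{-1}\bigl(\tilde V(\gamma^{(2)})\bigr)
\in B(I\times J).$$
This does not depend on $J$, and is compatible with enlarging $I$. It is
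unchanged if $I$ and $\gamma$ are shifted by $2\pi$, because
$\tilde\alpha_z\pi_O=\pi_{zO}$ for the shift $z$ by $(2\pi,2\pi)$. Now
$\Diff$ is the colimit, as a topological group, of the groups of
diffeomorphisms supported in intervals of the circle
\cite[Thm.\ 11]{He}. So $V_L$ extends to a continuous projective
representation of $\Diff$. By locality and inner continuity,
$V_L(\gamma)$ commutes with $B(I\times J)$ if $\gamma\vert_I=\id$. Hence
the action of $V_L(\gamma)$ on $B(I\times J)$ depends only on
$\gamma\vert_I$.

Let $I$ be short and $g\in M$ close to the identity. Choose $\gamma$,
supported in a slightly larger interval, which agrees with $g$ on $I$. On
$B(I\times J)$ we get
$$\Ad V_L(g)=\pi^{-1}\circ\Ad\tilde V(\gamma^{(2)})\circ\pi
=\pi^{-1}\circ\tilde\alpha_{(g,1)}\circ\pi=\alpha_{(g,1)}.$$
Thus $V_L$ extends $U\vert_{M\times1}$.

To prove covariance we may now assume $\gamma I=I$. For any
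$I_1\supset\bar I$, $\gamma$ agrees on $I$ with a diffeomorphism
supported in $I_1$. So $\Ad V_L(\gamma)$ maps $B(I\times J)$ into
$B(I_1\times J)$, and by outer continuity into itself. The same holds for
$\gamma^{-1}$.

The reflection $(u,v)\mapsto(-v,-u)$ yields $V_R$ in the same way.
Localized $V_L(\gamma)$ and $V_R(\gamma')$ lie in the algebras of
suitable complementary double cones, so they commute. The product
$V=V_LV_R$ has all the asserted properties.
\end{beweis}

\section{Partition functions and the $\mu$-index}

A torus can be glued from four copies of a rectangle. We shall represent
the rectangle by an element $X$ of a non-commutative $L^4$ space. The two
ways of cutting the torus into cylinders then correspond to the two sides
of the identity $\|XX^*\|_2=\|X^*X\|_2$.

Let $\varphi$ be a faithful normal state on a von Neumann algebra $R$,
with density $h$ in Haagerup's space $L^1(R)$ \cite{Te}. For a positive
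normal functional $\chi$ put
$$\Theta(\chi|\varphi)=\sup\bigl\{|\chi(x)|^2:\;x\in R,\;
\|h^{1/4}xh^{1/4}\|_2\leq1\bigr\}.$$
This is the exponential of the sandwiched R\'enyi divergence of order
$2$. The norm occurring here is $\|\Delta_\varphi^{1/4}x\Omega_\varphi\|$.
By Riesz' theorem and the self-duality of the positive cone,
$\Theta(\chi|\varphi)$ is finite if and only if $\chi$ has a density
$h^{1/4}yh^{1/4}$ with $0\leq y\in L^2(R)$. In that case it equals
$\|y\|_2^2$. A positive functional below $\chi$ then corresponds to
$y^{1/2}xy^{1/2}$ with $x\in R$, $0\leq x\leq1$.

\begin{satz}{Lemma}\label{L4}
Let $R$ have a cyclic and separating vector, let $\varphi'$ be a faithful
normal state on $R'$, and put $\Delta=d\varphi/d\varphi'$. Write
$\omega_\xi$ for the functional of a vector $\xi$. If
$\Theta(\omega_\xi\vert_R\,|\,\varphi)$ is finite, then
$\eta=\Delta^{-1/4}\xi$ exists and
$$\Theta(\omega_\eta\vert_{R'}\,|\,\varphi')
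=\Theta(\omega_\xi\vert_R\,|\,\varphi).$$
\end{satz}
\begin{beweis}{}
Identify the Hilbert space with $L^2(R)$, on which $R'$ acts from the
right. Let $k$ be the density of $\varphi'$. Then
$\Delta^{1/4}(Xk^{1/4})=h^{1/4}X$ for $X\in Rk^{1/4}$, and by closedness
for all $X\in L^4(R)$. By assumption $\xi\xi^*=h^{1/4}yh^{1/4}$. Polar
decomposition gives $\xi=h^{1/4}X$ with $X\in L^4(R)$ and $XX^*=y$. Hence
$\eta=Xk^{1/4}$, and $\omega_\eta$ has the density
$\eta^*\eta=k^{1/4}X^*Xk^{1/4}$ on $R'$. Both sides of the claim equal
$\|X\|_4^4$.
\end{beweis}

Let $O_k=I_k\times J_k$ be a chain of four double cones. In a suitable
projective coordinate, the inclusion of $I_1$ in the complement of $I_3$
takes the form $(-1,1)\subset(-e^{d_L},e^{d_L})$. We call $d_L$, and the
analogous number $d_R$ for $J_1,J_3$, the {\em distances} of $O_1$ and
$O_3$.

\begin{satz}{Lemma}\label{trace}
On $B(O_1)\vee B(O_3)$ one has
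$\Theta(\omega\,|\,\omega\otimes\omega)=\Tr e^{-2d_LL_0-2d_R\bar L_0}$.
\end{satz}
\begin{beweis}{}
Let $\Delta_k$ be the modular operator of $(B(O_k),\Omega)$. That of
$B(O_3')$ is $\Delta_3^{-1}$. We use the identity of Buchholz, D'Antoni
and Longo \cite[Sect.\ 3]{BDL2}, which holds in every positive energy
representation of $M$, for each of the two factors of $G$. It states that
the closure $S$ of $\Delta_3^{-1/4}\Delta_1^{-1/4}$ equals
$e^{-d_LL_0-d_R\bar L_0}$, up to unitary factors $U(g)$ on both sides.
For $x_k\in B(O_k)$,
$$\omega(x_1x_3)=\langle\Delta_3^{1/4}x_3^*\Omega,\;
S\,\Delta_1^{1/4}x_1\Omega\rangle .$$
The map $\Delta_3^{1/4}x_3\Omega\mapsto\Delta_3^{1/4}x_3^*\Omega$ is
antiunitary. So, as a functional of
$\Delta_1^{1/4}x_1\Omega\otimes\Delta_3^{1/4}x_3\Omega$, the right-hand
side has the Hilbert--Schmidt norm of $S$ as its norm. By Kaplansky's
theorem it suffices to test on the algebraic tensor product.
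\end{beweis}

Let $\GG$ be the group of increasing, piecewise smooth $C^2$
diffeomorphisms of $\RR$ commuting with the shift by $2\pi$. They are of
Sobolev class $H^s$ for $3<s<\frac72$. Every direct sum of irreducible
positive energy representations of $\Diff$ with a fixed central charge
extends continuously to such diffeomorphisms \cite{CDIT}. This applies to
all nets in this section, since $L_0$ and $\bar L_0$ have pure point
spectrum. By smooth approximation, the two properties of $V$ in
Thm.\ \ref{A} persist for $\GG\times\GG$.

We now describe the geometry. Fix $\beta>0$ and a rectangle in $\CC$
whose sides, counted counterclockwise, have lengths $s_1=s_3=2\pi$ and
$s_2=s_4=\beta$. Let side $k$ start at $z_k$ with unit direction $e_k$,
and let $\sigma$ be the arc length on it. Identify the boundary with
$\RR/2\pi\ZZ$, smoothly with respect to arc length, so that side $k$
becomes $I_k=((k-1)\frac\pi2,k\frac\pi2)$. Let $\rho_t\in\GG$ be the flow
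which multiplies $\tan\frac{\pi\sigma}{2s_k}$ by $e^{-2\pi t}$ on the odd
sides and by $e^{2\pi t}$ on the even sides.

Attach a half-infinite strip to each side. The rectangle together with
the two odd half-strips is an infinite strip $S_1$. Together with the two
even ones it is an infinite strip $S_2$. We add a point at each of the
four ends. For $-\frac14\leq{\rm Im}\,t\leq0$ define a closed curve by
$$r_t(\sigma)=z_k+e_k\frac{2s_k}\pi
\arctan\Bigl(\lambda_k\tan\frac{\pi\sigma}{2s_k}\Bigr),\qquad
\lambda_k=\begin{cases}-ie^{-2\pi t}&(k\hbox{ odd}),\\
e^{2\pi t}&(k\hbox{ even}).\end{cases}$$
Here $\lambda_k$ lies in the closed fourth quadrant, which $\arctan$ maps
onto the half-strip $0\leq{\rm Re}\,w\leq\frac\pi2$, ${\rm Im}\,w\leq0$.
So the $k$-th arc runs in the $k$-th half-strip. The curve is $C^2$ at
the corners, because $e_k/\lambda_k=e_{k+1}\lambda_{k+1}$ and the second
derivatives vanish there. It depends holomorphically on $t$, and
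$r_t=r_0\circ\rho_t$ for real $t$. The curve $r_0$ traces the boundary of
$S_1$, and $r_{-i/4}$ traces that of $S_2$.

Let $\Phi_j$ map $S_j$ conformally onto the unit disc. Define
$\gamma_1,\gamma_2\in\GG$ by
$$e^{i\gamma_1^{-1}(u)}=\Phi_1(r_0(u)),\qquad
e^{i\gamma_2^{-1}(u)}=\Phi_2(r_{-i/4}(u)).$$
On the odd sides $\Phi_1\circ r_0$ is a fractional linear function of
$\tan\frac{\pi\sigma}{2s_k}$. Hence, for $k=1,3$, the flow
$\gamma_1^{-1}\rho_t\gamma_1$ equals $\Lambda_I(t)$ on
$I=\gamma_1^{-1}I_k$. Mapping $S_1$ onto a half-plane by an exponential
shows that these two intervals have distance $\beta/2$. Likewise, for
$k=2,4$, the flow $\gamma_2^{-1}\rho_{-t}\gamma_2$ equals $\Lambda_I(t)$
on $I=\gamma_2^{-1}I_k$, and these two intervals have distance
$\beta'/2$, where
$$\beta'=4\pi^2/\beta .$$

Now take two numbers $\beta_L,\beta_R>0$. Apply this construction with
$\beta_L$ in the coordinate $u$, and with $\beta_R$ in the coordinate
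$\frac\pi2-v$. We denote the resulting pairs again by
$\rho_t,\gamma_1,\gamma_2$. The following objects are defined for every
diffeomorphism covariant net with pure point spectrum, completely
rational or not.

Put $O_k=I_k\times I_k$ and $\xi_j=V(\gamma_j)\Omega$. Let $\varphi_k$ be
the state on $B(O_k)$ given by $\xi_1$ for odd $k$, and by $\xi_2$ for
even $k$. Its modular group is $\Ad V(\rho_{\pm t})$, with the upper sign
for odd $k$. For comparison, let $\varphi_k^0$ be the state on $B(O_k)$
given by $V(\gamma,\gamma)\Omega$, where $\gamma\in\Diff$ satisfies
$\gamma^{-1}(u)=2u$ on $I_k$. Its modular group is $\Ad e^{\pm itK^0}$.
Here $K^0$ is the generator for the pair of fields
$(-\pi\sin2u,\,\pi\sin2v)$, normalized by $\omega(K^0)=0$. With the
Connes cocycles $w_k(t)=(D\varphi_k:D\varphi_k^0)_t\in B(O_k)$, the
formula
$$e^{itK}=w_1(t)\,w_2(-t)\,w_3(t)\,w_4(-t)\,e^{itK^0}$$
defines a unitary group.

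Under tensor products of nets, the $\xi_j$ and $e^{itK}$ are
multiplicative. Moreover, all the vectors used lie in the subspace
generated from $\Omega$ by the Virasoro subnet. The states
$\varphi_k,\varphi_k^0$ are thus invariant under the vacuum preserving
conditional expectations onto this subnet, and the $w_k$ are the cocycles
computed in it. Hence $e^{itK}$ preserves that subspace, and its
restriction depends only on the central charges and on
$\beta_L,\beta_R$.

\begin{satz}{Lemma}\label{norm}
If $B$ is completely rational, then $e^{itK}$ equals $V(\rho_t)$ up to a
phase, and the operator {\rm(\ref{Delta})} for the states $\varphi_k$ is
$\Delta=\mu^{-1/2}e^K$.
\end{satz}
\begin{beweis}{}
The first claim holds because both unitaries act in the same way on the
algebras $B(O_k)$. For the same reason, the operator (\ref{Delta}) for
the states $\varphi^0_k$ is $\Delta_0=\kappa\,e^{K^0}$ with some
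$\kappa>0$. We determine $\kappa$ as in \cite{KL2}. The shift by
$(\frac\pi2,\frac\pi2)$ permutes the states $\varphi_k^0$ cyclically and
reverses the sign of $K^0$. So, for these states,
$d(\psi^\circ\circ E^\circ)/d\psi=\kappa\,e^{-K^0}$, where
$E^\circ:N'\to N^\circ$ is the conditional expectation. By the definition
of the index \cite{Ko},
$$\frac{d(\psi\circ E)}{d\psi^\circ}
=\mu^{-1}\,\frac{d\psi}{d(\psi^\circ\circ E^\circ)} .$$
Hence $\kappa^2=\mu^{-1}$. The chain rule for spatial derivatives gives
$\Delta^{it}=w_1(t)w_2(-t)w_3(t)w_4(-t)\Delta_0^{it}$.
\end{beweis}

\begin{satz}{Proposition}\label{rect}
Up to a phase,
$$e^{-K/4}\xi_1=\exp\Bigl(\frac{c_L(\beta_L'-\beta_L)
+c_R(\beta_R'-\beta_R)}{96}\Bigr)\;\xi_2 .$$
\end{satz}
\begin{beweis}{}
By the preceding remarks it suffices to treat the chiral net $\Vir_c$,
with one parameter $\beta$. We start with $c=8$, where we may work in the
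$E_8$ lattice net. It is completely rational with $\mu=1$ \cite{DX}. Its
character $e^{\beta/3}\Tr e^{-\beta L_0}$ is the cube root of the modular
function $j$, and is invariant under $\beta\mapsto\beta'$. By Lemmas
\ref{L4}--\ref{norm}, $\xi_1$ lies in the domain of $e^{-K/4}$. Thus
$\xi(t)=e^{-itK}\xi_1$ is continuous for $-\frac14\leq{\rm Im}\,t\leq0$
and holomorphic inside.

These vectors lie in the Fock space of the eight Cartan currents. Let
$\JJ$ denote any of the currents, and let $\zeta$ run through the domain
of the square root of the particle number. Then $\JJ(f)\zeta$ is
continuous in $f\in H^{1/2}(S^1)$. The operators $V(\gamma)$ implement
the Bogoliubov transformations $\JJ(f)\mapsto\JJ(f\circ\gamma^{-1})$, and
preserve this domain. The multiples of $\Omega$ are the only vectors
orthogonal to all $\JJ(\bar f)\zeta$ for which $f$ extends
holomorphically to the disc. Therefore the multiples of $\xi_1$ are
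characterized by orthogonality to all
$\JJ(\overline{h\circ r_0})\zeta$, where $h$ is holomorphic on $S_1$ with
finite Dirichlet integral. The same holds for $\xi_2$, with $r_{-i/4}$
and $S_2$.

Let $\Psi$ map the cross $S_1\cup S_2$ conformally onto the disc, and let
$h$ be a polynomial in $\Psi$. At the corners
$\Psi'(z)=O(|z-z_k|^{-1/3})$. At each end, Schwarz reflection shows that
$\Psi$ is holomorphic in the exponential coordinate. So $h\circ r_t$ is
bounded in $H^1(S^1)$, locally uniformly in $t$. As an $H^{1/2}$-valued
function of $t$, it is therefore continuous on the closed strip and
holomorphic inside. The function
$$t\mapsto\langle\JJ(\overline{h\circ r_t})\zeta,\;\xi(t)\rangle$$
has the same properties (scalar products are linear on the right). It
vanishes for real $t$, because there $\xi(t)$ is a multiple of
$V(\rho_{-t})\xi_1$. So it also vanishes at $t=-i/4$. By the
Carleman--Farrell theorem, the polynomials are dense in the Dirichlet
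space of the Jordan domain $\Psi(S_2)$. We conclude that $e^{-K/4}\xi_1$
is a multiple of $\xi_2$.

For any $c$, put $a(c)=\log\|e^{-K/4}\xi_1\|\in(-\infty,\infty]$. In the
$E_8$ net, Lemmas \ref{L4} and \ref{trace} now give
$\Tr e^{-\beta L_0}=e^{4a(8)}\Tr e^{-\beta'L_0}$. Hence
$a(8)=(\beta'-\beta)/12$.

The Virasoro subnet of $\Vir_c\otimes\Vir_{c'}$ is $\Vir_{c+c'}$. So
$a(c+c')=a(c)+a(c')$. Also, $e^{-K/4}\xi_1$ exists and is proportional to
$\xi_2$ for $c+c'$ if and only if this holds for both $c$ and $c'$. It
therefore holds for all multiples of $8$. Taking $c'=8n-c>1$, we see that
it holds for every $c$. Finally, for $c>1$ the Hilbert spaces, algebras
and states form measurable fields in $c$, and hence so do the cocycles.
The additive function $a$ is thus measurable, and so it is linear.
\end{beweis}

\begin{beweis}{ of Theorem \ref{B}}
Write $\beta=(\beta_L,\beta_R)$, $\beta'=(\beta_L',\beta_R')$ and
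$$z(\beta)=\Tr e^{-\beta_L(L_0-c_L/24)-\beta_R(\bar L_0-c_R/24)}.$$
Suppose that $z(\beta)$ is finite. For the above chain and states put
$$\Theta_\beta=\Theta(\omega_{\xi_1}\vert_N\,|\,\psi),\qquad
\hat\Theta_\beta=\Theta(\omega_{\xi_1}\vert_{\hat N}\,|\,\psi\circ E).$$
Conjugating with $V(\gamma_1)$ and using Lemma \ref{trace}, we find
$\Theta_\beta=\Tr e^{-\beta_LL_0-\beta_R\bar L_0}$. Since $E$ induces the
orthogonal projection of $L^2(\hat N)$ onto $L^2(N)$, we also have
$\Theta(\omega_{\xi_1}\circ E\,|\,\psi\circ E)=\Theta_\beta$. The
Pimsner--Popa inequality $\omega_{\xi_1}\leq\mu\,\omega_{\xi_1}\circ E$
then shows that $\hat\Theta_\beta$ is finite.

Apply Lemma \ref{L4} to $\hat N$. By Lemma \ref{norm} the vector $\eta$
is $\mu^{1/8}e^{-K/4}\xi_1$, which is given by Prop.\ \ref{rect}. Note
that $\Theta$ is homogeneous of degree four in the vector. Evaluating it
on $N^\circ$ by Lemma \ref{trace}, we obtain
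\begin{equation}\label{main}
\sqrt\mu\;\,\frac{z(\beta')}{z(\beta)}
=\frac{\hat\Theta_\beta}{\Theta_\beta}.
\end{equation}
In particular $z(\beta')$ is finite. By hypothesis this applies to all
large $\beta_L,\beta_R$, so $z$ is finite everywhere by monotonicity.

If $\mu=1$, then $\hat N=N$ and (\ref{main}) reads $z(\beta')=z(\beta)$.
Analytic continuation in $\beta_L$ and $\beta_R$ gives (M2). Since
$L_0-\bar L_0$ has integer spectrum,
$Z(\tau+1)=e^{-2\pi i(c_L-c_R)/24}Z(\tau)$. The relation $(ST)^3=1$ in
the modular group then forces $c_L-c_R\in8\ZZ$.

It remains to prove the limit formula, which also shows that (M2) implies
(M1). Let $\beta_L=\beta_R\to\infty$. Then $\Theta_\beta\to1$ by the
uniqueness of the vacuum. In view of (\ref{main}), we have to show that
$\hat\Theta_\beta\to1$.

By covariance we may compute with the vacuum state, for a chain in which
$O_3$ is fixed and $O_1$ shrinks to a point. By (R1) the algebras
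$\hat N$ decrease to $B(O_3)$. By Lemma \ref{spatial} the states
$\psi\circ E$ are restrictions of a single normal state, which equals
$\omega$ on $B(O_3)$. Weak compactness of the unit ball gives
\begin{equation}\label{close}
\|(\omega-\psi\circ E)\vert_{\hat N}\|\to0 .
\end{equation}
Let $h$ be the density of $\psi\circ E$, and let $y,y_0\in L^2(\hat N)$
correspond to $\omega$ and $\omega\circ E$. Then
$y=\mu\,y_0^{1/2}xy_0^{1/2}$ with $x\in\hat N$, $0\leq x\leq1$. We have
$\|y_0-h^{1/2}\|_2^2=\Theta_\beta-1\to0$. Kosaki's generalized
Powers--St{\o}rmer inequality \cite[Appendix]{HN} states that
$\|y_0^{1/2}-h^{1/4}\|_4^2\leq\|y_0-h^{1/2}\|_2$. So
$y=\mu\,h^{1/4}xh^{1/4}+o(1)$ in $L^2$. Together with (\ref{close}), this
gives
$$\hat\Theta_\beta=\|y\|_2^2=\mu\,\omega(x)+o(1)
=\mu\,\psi(E(x))+o(1)=\langle h^{1/2},y\rangle+o(1).$$
As $\langle h^{1/2},y\rangle=\omega(1)=1$, the proof is complete.
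\end{beweis}

\section{Conclusion}

We have shown that Haag duality, the split property and a finite
$\mu$-index force a two-dimensional M\"obius covariant theory to contain
chiral stress-energy tensors. The chiral observables presupposed by the
tensor product subfactor of such a theory therefore always exist. When
the partition function is finite, it determines the $\mu$-index, and its
invariance under $\tau\mapsto-1/\tau$ is equivalent to the absence of
superselection sectors.

Two questions remain open. We do not know whether Thm.\ \ref{A} holds
without (R3), which entered its proof only through Lemma \ref{spatial}.
Nor have we shown that the trace class condition is automatic for nets
which are not chiral.

\small
\begin{thebibliography}{99}\itemsep0pt
\bibitem{BCKLM} V. Benedetti, H. Casini, Y. Kawahigashi, R. Longo,
J. M. Mag\'an: Modular invariance as completeness, Phys.\ Rev.\ D
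{\bf 110} (2024) 125004.
\bibitem{BCL} P. Bertozzini, R. Conti, R. Longo: Covariant sectors with
infinite dimension and positivity of the energy, Commun.\ Math.\ Phys.\
{\bf 193} (1998) 471--492.
\bibitem{BR} O. Bratteli, D. W. Robinson: Operator Algebras and Quantum
Statistical Mechanics 1, 2nd ed., Springer, 1987.
\bibitem{BGL} R. Brunetti, D. Guido, R. Longo: Modular structure and
duality in conformal quantum field theory, Commun.\ Math.\ Phys.\
{\bf 156} (1993) 201--219.
\bibitem{BDL2} D. Buchholz, C. D'Antoni, R. Longo: Nuclearity and thermal
states in conformal field theory, Commun.\ Math.\ Phys.\ {\bf 270} (2007)
267--293.
\bibitem{BDL1} D. Buchholz, S. Doplicher, R. Longo: On Noether's theorem
in quantum field theory, Ann.\ Phys.\ {\bf 170} (1986) 1--17.
\bibitem{Ca} S. Carpi: Quantum Noether's theorem and conformal field
theory: a study of some models, Rev.\ Math.\ Phys.\ {\bf 11} (1999)
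519--532.
\bibitem{CDIT} S. Carpi, S. Del Vecchio, S. Iovieno, Y. Tanimoto:
Positive energy representations of Sobolev diffeomorphism groups of the
circle, Anal.\ Math.\ Phys.\ {\bf 11} (2021) 12.
\bibitem{CW} S. Carpi, M. Weiner: On the uniqueness of diffeomorphism
symmetry in conformal field theory, Commun.\ Math.\ Phys.\ {\bf 258}
(2005) 203--221.
\bibitem{Co} A. Connes: On the spatial theory of von Neumann algebras,
J.\ Funct.\ Anal.\ {\bf 35} (1980) 153--164.
\bibitem{DX} C. Dong, F. Xu: Conformal nets associated with lattices and
their orbifolds, Adv.\ Math.\ {\bf 206} (2006) 279--306.
\bibitem{EL} L. Eberhardt, N. Levine: Classification of $c=1$ CFTs,
arXiv:2609.16111.
\bibitem{GW} R. Goodman, N. R. Wallach: Projective unitary
positive-energy representations of ${\rm Diff}(S^1)$, J.\ Funct.\ Anal.\
{\bf 63} (1985) 299--321.
\bibitem{He} A. Henriques: Loop groups and diffeomorphism groups of the
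circle as colimits, Commun.\ Math.\ Phys.\ {\bf 366} (2019) 537--565.
\bibitem{HT} A. G. Henriques, J. E. Tener: A genus zero functorial CFT
associated to the vacuum sector of a conformal net, arXiv:2608.24437.
\bibitem{HN} F. Hiai, Y. Nakamura: Distance between unitary orbits in von
Neumann algebras, with an appendix by H. Kosaki, Pacific J.\ Math.\
{\bf 138} (1989) 259--294.
\bibitem{KL1} Y. Kawahigashi, R. Longo: Classification of two-dimensional
local conformal nets with $c<1$ and 2-cohomology vanishing for tensor
categories, Commun.\ Math.\ Phys.\ {\bf 244} (2004) 63--97.
\bibitem{KL2} Y. Kawahigashi, R. Longo: Noncommutative spectral
invariants and black hole entropy, Commun.\ Math.\ Phys.\ {\bf 257}
(2005) 193--225.
\bibitem{KLM} Y. Kawahigashi, R. Longo, M. M\"uger: Multi-interval
subfactors and modularity of representations in conformal field theory,
Commun.\ Math.\ Phys.\ {\bf 219} (2001) 631--669.
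\bibitem{Ko} H. Kosaki: Extension of Jones' theory on index to arbitrary
factors, J.\ Funct.\ Anal.\ {\bf 66} (1986) 123--140.
\bibitem{LX} R. Longo, F. Xu: Topological sectors and a dichotomy in
conformal field theory, Commun.\ Math.\ Phys.\ {\bf 251} (2004) 321--364.
\bibitem{Ma} G. Mack: Introduction to conformal invariant quantum field
theory in two and more dimensions, in: Nonperturbative Quantum Field
Theory, Plenum, 1988.
\bibitem{MTW} V. Morinelli, Y. Tanimoto, M. Weiner: Conformal covariance
and the split property, Commun.\ Math.\ Phys.\ {\bf 357} (2018) 379--406.
\bibitem{R1} K.-H. Rehren: Chiral observables and modular invariants,
Commun.\ Math.\ Phys.\ {\bf 208} (2000) 689--712.
\bibitem{R2} K.-H. Rehren: Canonical tensor product subfactors, Commun.\
Math.\ Phys.\ {\bf 211} (2000) 395--406.
\bibitem{R3} K.-H. Rehren: Locality and modular invariance in 2D
conformal QFT, Fields Inst.\ Commun.\ {\bf 30} (2001) 341--354.
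\bibitem{SW} B. Schroer, H.-W. Wiesbrock: Modular theory and geometry,
Rev.\ Math.\ Phys.\ {\bf 12} (2000) 139--158.
\bibitem{Te} M. Terp: $L^p$ spaces associated with von Neumann algebras,
Notes, Copenhagen University, 1981.
\bibitem{TL} V. Toledano Laredo: Integrating unitary representations of
infinite-dimensional Lie groups, J.\ Funct.\ Anal.\ {\bf 161} (1999)
478--508.
\bibitem{W} M. Weiner: Conformal covariance and related properties of
chiral QFT, Ph.D.\ thesis, arXiv:math/0703336.
\end{thebibliography}
\end{document}
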